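\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\WW}{\mathcal W}
\newcommand{\les}{\lesssim}

\title[Scattering for supercritical wave equations without symmetry]{Scattering for bounded solutions of supercritical wave equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the energy-supercritical wave equation in any dimension $d\ge3$, focusing or defocusing, we show that a bound on the critical Sobolev norm forces global existence and scattering. No symmetry is assumed. Every supercritical power is allowed when $d\le6$; when $d\ge7$ the power must be an odd integer or exceed $(d-2)/2$. The main step is a proof of the conjecture of Duyckaerts, Kenig, and Merle that zero is the only solution with the compactness property.
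\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the semilinear wave equation
\begin{equation}\label{NLW}
\begin{split}
&\partial_t^2u-\Delta u=F(u):=\iota|u|^{p-1}u\qquad\text{in } I\times\R^d,\\
&\vec u(0)=(u_0,u_1)\in\HH:=\dot H^{s_p}\times\dot H^{s_p-1}(\R^d).
\end{split}
\end{equation}
Here $d\ge3$, $u$ is real valued, $\vec u=(u,\partial_tu)$, and $\iota=1$ (focusing) or $\iota=-1$ (defocusing). We put $a=2/(p-1)$ and $s_p=d/2-a$, and we assume throughout that
\begin{equation}\label{p}
p>\frac{d+2}{d-2},\qquad\text{and}\qquad p>\frac{d-2}2\ \text{ or $p$ is an odd integer.}
\end{equation}
The first condition says that $s_p>1$. The second asks for some smoothness of $F$, and it follows from the first when $d\le6$. The translations and dilations
\[
g_{\rho,y}(f_0,f_1)=\Big(\rho^{-a}f_0\Big(\frac{\cdot-y}{\rho}\Big),\ \rho^{-a-1}f_1\Big(\frac{\cdot-y}\rho\Big)\Big)
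\]
come from symmetries of the equation and are unitary on $\HH$. We prove the following.

\begin{Theorem}\label{main}
Let $d\ge3$, $\iota=\pm1$, and let $p$ satisfy \eqref{p}. Let $u$ be a solution of \eqref{NLW} with maximal interval of existence $(T_-,T_+)$, and suppose that
\[
A:=\sup_{0\le t<T_+}\|\vec u(t)\|_{\HH}<\infty .
\]
Then $T_+=\infty$, and $\vec u(t)$ scatters in $\HH$ to a free wave as $t\to\infty$. Moreover, the norm of $u$ in $L^p([0,\infty);L^{dp(p-1)/(p+1)})$ is bounded by a constant depending only on $d$, $p$, and $A$.
\end{Theorem}

A maximal solution has the \emph{compactness property} if there are $\rho(t)>0$ and $x(t)\in\R^d$ such that $\{g_{\rho(t),x(t)}^{-1}\vec u(t):T_-<t<T_+\}$ is precompact in $\HH$. Theorem~\ref{main} will be deduced from a rigidity statement.

\begin{Theorem}\label{rigid}
Let $d$, $\iota$, $p$ be as above. The only solution of \eqref{NLW} with the compactness property is $u\equiv0$.
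\end{Theorem}

Results like Theorem~\ref{main} were first proved for the defocusing equation. Kenig and Merle \cite{KM11} treated radial solutions in dimension three. Killip and Visan removed the symmetry assumption there for odd integers $p$ \cite{KV1}, and treated radial solutions in all dimensions for a range of powers \cite{KV2}. Bulut \cite{B1,B2} treated the cubic equation without symmetry for $d\ge5$.

For the focusing equation, all earlier results known to us require radial data and an odd dimension. They are due to Duyckaerts, Kenig, and Merle \cite{DKM14} for $d=3$, to Dodson and Lawrie \cite{DL} for $d=5$, and to Camliyurt and Kenig \cite{CK} for odd $d\ge7$ and odd integers $p$. These works use exterior energy estimates for radial free waves (see \cite{KLLS}) to compare a compact solution with a singular stationary one. Without symmetry, Duyckaerts, Kenig, and Merle \cite[Section~3]{DKM15} showed that solutions with the compactness property are global. They conjectured the focusing case of Theorem~\ref{rigid} there, for $p$ odd or large enough ($p>d/2$ being sufficient). The corresponding conjecture for the energy-critical equation, where traveling waves exist, was recently settled in dimension three by Chen, Holmer, and Shen \cite{CHS}; we do not use their work.

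Theorem~\ref{main} thus removes the radial symmetry and the parity of the dimension from \cite{DKM14,DL,CK}, and it allows non-integer powers in every dimension. It has two limitations. It says nothing about powers $p\le(d-2)/2$ that are not odd integers, which occur only when $d\ge7$. It also shows only that the critical norm of a non-scattering solution is unbounded. For radial solutions in dimension three, the norm is known to tend to infinity \cite{DR}.

\subsection{Overview of the proof of Theorem~\ref{main}}
We use the concentration compactness/rigidity method of Kenig and Merle \cite{KM08}. Sections~\ref{sec:cauchy} and~\ref{sec:cc} reduce Theorem~\ref{main} to Theorem~\ref{rigid}. Because $F$ has limited smoothness, the reduction is done with weak limits in place of a perturbation theorem.

A counterexample to Theorem~\ref{rigid} can be taken global, with $\rho(t)\le1$. We first show that its center $x(t)$ moves strictly slower than light. In the defocusing case with $d=3$, Killip and Visan \cite{KV1} derived this from the energy flux. Our proof uses only that small solutions leave every half-space which recedes at the speed of light, so the sign of $F$ plays no role.

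Consequently, a light ray cannot pass near the center both in the distant past and in the distant future. In Sections~\ref{sec:channels} and~\ref{sec:decay} we turn this into an identity in the translation representation of Lax and Phillips \cite{LP}. The identity does the work of both the double Duhamel argument \cite{CKSTT,KV1} and the channels of energy. It shows that $u$ decays almost like $|x-x(t)|^{2-d}$. The conservation laws then give $\rho(t)\sim1$ and $x(t)=\ell t+O(1)$ with $|\ell|<1$.

After a Lorentz transformation, the solution stays near the time axis. Virial identities do not seem to exclude this in the focusing case. Instead, we put an invariant measure on the closure of the time translates of $u$. The spectral theorem turns the equation for $u(t+h)-u(t)$ into a family of Helmholtz equations with nonzero frequencies. We then argue as in proofs of the absence of embedded eigenvalues \cite{Kato,KT}, using a Carleman estimate that is uniform in the frequency (Section~\ref{sec:helm}). This produces a nonzero stationary solution of finite energy, which Pohozaev's identity forbids.

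\section{The Cauchy problem}\label{sec:cauchy}

We write $\HH^\gamma=\dot H^\gamma\times\dot H^{\gamma-1}$. A norm without subscript is that of $\HH=\HH^{s_p}$. The free evolution $S(t)$ acts on pairs, and Duhamel's formula reads
\[
S(-t_2)\vec u(t_2)-S(-t_1)\vec u(t_1)=\int_{t_1}^{t_2}S(-t)(0,\Box u(t))\,dt,\qquad\Box=\partial_t^2-\Delta .
\]
Space-time norms of $S(t)f$ refer to its first component. Let $\varphi$ be a smooth radial function, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $k\in\mathbb Z$ we set $P_{\le k}=\varphi(2^{-k}D)$, $P_{>k}=1-P_{\le k}$, and $P_k=P_{\le k}-P_{\le k-1}$. We also set $\chi_R(x)=1-\varphi(2x/R)$, so that $\chi_R=1$ for $|x|\ge R$. Multiplication by $\chi_R$ is bounded on $\dot H^\gamma$ for $|\gamma|<d/2$, uniformly in $R$, and tends strongly to $0$ as $R\to\infty$. The Hardy--Littlewood maximal operator in $x$ is denoted by $\MM$.

Condition \eqref{p} implies $p>2$, $a<(d-2)/2$, and $p+1<d/a$. Recall that $\dot H^{s_p}\subset L^{d/a}$. Let $\sigma=s_p-1>0$, so that $\sigma+a=(d-2)/2$. By \eqref{p} we can fix a non-integer $\mu>1$ and a number $\nu$ with
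\begin{equation}\label{munu}
F\in C^\mu_{\rm loc}(\R),\qquad a<\nu<\mu-\sigma .
\end{equation}

\subsection{Strichartz estimates and function spaces}
We need only the following non-endpoint estimates.

\begin{Lemma}[Strichartz estimates, \cite{GV}]\label{Str}
Let $2<m,q<\infty$ with $\frac1m<\frac{d-1}2(\frac12-\frac1q)$. For any interval $I\ni t_0$,
\[
\|P_ku\|_{L^m(I;L^q)}\les2^{k(\frac d2-1-\frac1m-\frac dq)}\big(\|P_k\vec u(t_0)\|_{\HH^1}+\|P_k\Box u\|_{L^1(I;L^2)}\big).
\]
If the exponent of $2^k$ is zero, the estimate also holds without $P_k$.
\end{Lemma}

Define $q_0=\frac{dp(p-1)}{p+1}$ and $\frac1{q_1}=\frac12-\frac{p+1}{dp}$. Then
\[
q_0>2p,\qquad\frac{p-1}{q_0}+\frac1{q_1}=\frac12,\qquad\frac1p+\frac d{q_1}=\frac d2-1,\qquad\frac d{q_1}-\frac d{q_0}=\sigma .
\]
Lemma~\ref{Str} applies to $(p,q_1)$ and to all nearby pairs. On an interval $I$ we put $S_p(I)=L^p(I;L^{q_0})$ and
\[
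X_k(u)=2^{k\sigma}\|P_ku\|_{L^pL^{q_1}}+\sup_{t\in I}\|P_k\vec u(t)\|,\qquad Y_k(h)=2^{k\sigma}\|P_kh\|_{L^1L^2}.
\]
The $\ell^2$ norms of these sequences are denoted by $\|u\|_{X(I)}$ and $\|h\|_{Y(I)}$. Lemma~\ref{Str}, the energy inequality, and the embedding $\dot B^\sigma_{q_1,p}\subset L^{q_0}$ (valid since $p\le q_0$) give
\begin{equation}\label{XS}
X_k(u)\les\|P_k\vec u(t_0)\|+Y_k(\Box u),\qquad
\|u\|_{S_p}^p\les\sum_k2^{kp\sigma}\|P_ku\|_{L^pL^{q_1}}^p\les\|u\|_X^p .
\end{equation}

We also use frequency weights, in the spirit of frequency envelopes. Let $\WW$ be the set of sequences $w$ with $w_k=1$ for $k\le0$ and $w_k\le w_{k+1}\le2^\nu w_k$ for all $k$. We set
\[
\|f\|_w=\sup_kw_k\|P_kf\|.
\]

\subsection{Nonlinear estimates}
The next two lemmas are proved in the Appendix. Let
\[
B_k(u,v)=2^{k\sigma}\MM\Big[(\MM u)^{p-1}\sum_j\min(1,2^{\mu(j-k)})\MM P_jv\Big].
\]

\begin{Lemma}[Chain rule]\label{chain}
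For $u\in L^{q_0}(\R^d)$ we have $2^{k\sigma}|P_kF(u)|\les B_k(u,u)$ almost everywhere.
\end{Lemma}

\begin{Lemma}\label{cut}
For each $R>0$ we have $\|\chi_Rf\|_w\les_R\|f\|_w$, uniformly in $w\in\WW$ and $f\in\HH$.
\end{Lemma}

Put $\theta_n=\min(2^{\sigma n},2^{-(\mu-\sigma)n})$. The maximal theorem and H\"older's inequality give
\begin{equation}\label{B}
\|B_k(u,v)\|_{L^1L^2}\les\sum_j\theta_{k-j}2^{j\sigma}\|(\MM u)^{p-1}\MM P_jv\|_{L^1L^2}\les\|u\|_{S_p}^{p-1}\sum_j\theta_{k-j}X_j(v).
\end{equation}
By \eqref{munu}, convolution with $\theta$ is bounded on $\ell^2$, and on $\ell^\infty$ with weight $w$ uniformly in $w\in\WW$. Hence
\begin{equation}\label{tame}
\|F(u)\|_Y\les\|u\|_{S_p}^{p-1}\|u\|_X,\qquad\sup_kw_kY_k(F(u))\les\|u\|_{S_p}^{p-1}\sup_kw_kX_k(u).
\end{equation}

\subsection{Local well-posedness}

\begin{definition}
A solution of \eqref{NLW} on $I$ is a distributional solution with $\vec u\in C(I;\HH)$ and $u\in S_p(J)$ for every compact $J\subset I$.
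\end{definition}

\begin{Theorem}\label{LWP}
\textup{(a)} If the data of two solutions at time $t_0$ agree on the ball $B(x_0,R)$, then the solutions agree for $|x-x_0|<R-|t-t_0|$. This remains true if they are only weakly continuous in $\HH$.

\textup{(b)} For each $A$ there is $\delta_0(A)>0$ with the following property. If $0\in I$, $\|f\|\le A$, and $\|S(t)f\|_{S_p(I)}\le\delta\le\delta_0(A)$, then the solution with data $f$ exists on $I$, with $\|u\|_{S_p(I)}\le2\delta$ and $\|u\|_{X(I)}\les\|f\|$. In particular, small data give global solutions.

\textup{(c)} If $\|u\|_{S_p(I)}\le M$, $t_0\in I$, and $w\in\WW$, then $\|u\|_{X(I)}\les_M\|\vec u(t_0)\|$ and
\[
\sup_kw_kX_k(u)\les_M\|\vec u(t_0)\|_w,\qquad\sup_kw_kY_k(F(u))\les_M\|u\|_{S_p(I)}^{p-1}\|\vec u(t_0)\|_w .
\]
The solution extends past any finite endpoint of $I$ and scatters at any infinite one.
\end{Theorem}

\begin{proof}
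(a) In the cone $\mathcal C$ in question, the difference $u-v$ equals the linear wave with zero data and source $1_{\mathcal C}(F(u)-F(v))$. Lemma~\ref{Str} gives
\begin{equation}\label{cone}
\|u-v\|_{L^pL^{q_1}(\mathcal C)}\les\big(\|u\|_{S_p}+\|v\|_{S_p}\big)^{p-1}\|u-v\|_{L^pL^{q_1}(\mathcal C)} .
\end{equation}
The norms are finite since $q_1<q_0$, and we conclude by subdividing the time interval.

(b) Since $p>2$, \eqref{XS} and \eqref{tame} show that the Picard iterates keep the bounds $2\delta$ in $S_p$ and $C\|f\|$ in $X$. By the argument for \eqref{cone}, they converge in $L^pL^{q_1}$ on every bounded cone. The limit solves the equation and obeys the same bounds. It is continuous in $\HH$ because $F(u)\in Y(I)$.

(c) By (a) and (b), $u\in X(J)$ for compact $J\subset I$. For bounded $w$, the estimates follow from \eqref{XS} and \eqref{tame} after dividing $I$ into intervals of small $S_p$ norm. A general $w$ is handled by truncation. Since $F(u)\in Y(I)$, the function $S(-t)\vec u(t)$ converges in $\HH$ at both endpoints. This gives the last assertion.
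\end{proof}

The next lemma, of Brezis--Lieb type, replaces perturbation theory. It is important that $\eta_0$ and $C_0$ do not depend on the interval or on the size of the solutions.

\begin{Lemma}\label{weak}
There are $\eta_0,C_0>0$, depending only on $d$ and $p$, such that the following holds. Let $u_n$ be solutions on a compact interval $J\ni t_0$, bounded in $S_p(J)$, with $\vec u_n(t_0)\rightharpoonup f$ in $\HH$. Then the solution $U$ with $\vec U(t_0)=f$ exists on $J$. For each $t\in J$ we have $\vec u_n(t)\rightharpoonup\vec U(t)$, and $F(u_n(t))\to F(U(t))$ in $L^1_{\rm loc}$. If $\eta:=\limsup_n\|\vec u_n(t_0)-f\|\le\eta_0$, then
\[
\limsup_n\|u_n-U\|_{X(J)}\le C_0\eta .
\]
\end{Lemma}

\begin{proof}
The sequence is bounded in $X(J)$, and by the equation it is equicontinuous in the weak topology of $\HH$. As $p<d/a$, Rellich's theorem allows us to pass to the limit in $F(u_n(t))$. Every limit point is therefore a weakly continuous solution in $S_p(J)$ with data $f$. Theorem~\ref{LWP}(a),(c) now gives all assertions except the last.

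Let $r_n=u_n-U$. We claim that, uniformly over intervals $J'\subset J$,
\begin{equation}\label{BL}
\|F(u_n)-F(U)\|_{Y(J')}\le C(d,p)\|r_n\|_{X(J')}^p+o(1).
\end{equation}
Together with \eqref{XS} and a continuity argument in $J'$, this finishes the proof.

Fix a large $R$. On the set $\{|k|\le R,\ |x|\le R\}$, the functions $P_k(F(u_n)-F(U))$ are bounded and tend to $0$ pointwise. Off this set we use Lemma~\ref{chain}:
\[
2^{k\sigma}|P_k(F(u_n)-F(U))|\les B_k(r_n,r_n)+B_k(U,U)+B_k(U,r_n)+B_k(r_n,U).
\]
The first term gives the main term of \eqref{BL}. The contribution of the second tends to $0$ as $R\to\infty$. It remains to show that the last two tend to $0$ in $\ell^2_kL^1_tL^2_x$.

For each $t$, both $r_n(t)$ and $P_jr_n(t)$ are bounded in $L^{d/a}$ and tend to $0$ in $L^2_{\rm loc}$. The same is then true of their maximal functions. By interpolation with the $S_p$ bound, $(\MM r_n)^{p-1}\to0$ in $L^1_tL^2_{\rm loc}$. Approximating $\MM P_jU$ in $L^pL^{q_1}$ by bounded functions of compact support, we get $\|(\MM r_n)^{p-1}\MM P_jU\|_{L^1L^2}\to0$ for each $j$. By \eqref{B} and dominated convergence in $j$, we have $B(r_n,U)\to0$.

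For $B(U,r_n)$, we may likewise replace $(\MM U)^{p-1}$ in \eqref{B} by a bounded function $h$ of compact support. Then $2^{j\sigma}\|h\MM P_jr_n\|_{L^1L^2}$ tends to $0$ for each $j$. By Bernstein's inequality it is $O(\min(2^{-j},2^{j\sigma}))$. This proves \eqref{BL}.
\end{proof}

\begin{Corollary}[Continuity of the flow]\label{cont}
Let $U$ be a solution on a closed interval $J\ni t_0$, possibly unbounded, with $U\in S_p(J)$. Let $\vec u_n(t_0)\to\vec U(t_0)$ in $\HH$. For large $n$ the solutions $u_n$ exist on $J$ and are bounded in $S_p(J)$. They converge to $U$ in $X(J')$ for each compact interval $J'\subset J$.
\end{Corollary}

\begin{proof}
The set $\{S(-t)\vec U(t):t\in J\}$ is precompact by Theorem~\ref{LWP}(c). So $J$ is a finite union of intervals on which the free waves generated by this set all have small $S_p$ norm. Apply Theorem~\ref{LWP}(b) and Lemma~\ref{weak} on these intervals in turn, starting from $t_0$.
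\end{proof}

\section{Concentration compactness procedure}\label{sec:cc}

Let $\GG$ be the group generated by space-time translations and the scaling of \eqref{NLW}. It acts on solutions and preserves $S_p$ norms. Through its action on free waves, it also acts unitarily on $\HH$. Let $\GG_0=\{g_{\rho,y}\}\subset\GG$. We shall often use the standard fact that
\begin{equation}\label{escape}
g_n\to0\ \text{ in the weak operator topology if $g_n$ leaves every compact subset of $\GG$.}
\end{equation}
To see this, test on data with Fourier transform in $C_c^\infty(\R^d\setminus\{0\})$. Divergent scales separate the Fourier supports, divergent times give dispersive decay, and divergent positions are handled by the Riemann--Lebesgue lemma. It follows that
\begin{equation}\label{proper}
\{g\in\GG_0:gK_1\cap K_2\ne\emptyset\}\ \text{ is compact if $K_1,K_2\subset\HH\setminus\{0\}$ are compact.}
\end{equation}

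\subsection{Existence and compactness of a critical solution}
Let $\Theta(A)$ be the supremum of $\|u\|_{S_p(I)}$ over all solutions, on all intervals $I$, with $\sup_I\|\vec u(t)\|\le A$. Put $A_C=\sup\{A:\Theta(A)<\infty\}$. By Theorem~\ref{LWP}, we have $A_C>0$, and Theorem~\ref{main} follows if $A_C=\infty$.

The next lemma is the usual Palais--Smale property (compare \cite{KM08,KV1}). Its proof combines a count of bubbles in the manner of Bourgain \cite{Bo} with the orthogonality argument of Bahouri and G\'erard \cite{BG}.

\begin{Lemma}\label{PS}
Assume $A_C<\infty$. Let $u_n$ be solutions on $I_n\ni0$ with $\limsup_n\sup_{I_n}\|\vec u_n(t)\|\le A_C$. Suppose that their $S_p$ norms on $I_n\cap\{t>0\}$ and on $I_n\cap\{t<0\}$ tend to infinity (the value $\infty$ is allowed). Then a subsequence of $g_n\vec u_n(0)$ converges in $\HH$ for some $g_n\in\GG_0$.
\end{Lemma}

\begin{proof}
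We pass to subsequences freely. For $j\ge0$ and $n$ large, define $0=t_n^0<t_n^1<\cdots$ by requiring $\|u_n\|_{S_p(I_n^j)}=1$, where $I_n^j=[t_n^j,t_n^{j+1}]$.

\emph{Step 1.} There are $c>0$, independent of $j$ and $n$, and $h_n^j\in\GG$ such that $u_n^j=h_n^ju_n$ satisfies
\begin{equation}\label{box}
|P_0u_n^j|\ge c\quad\text{on }[0,c]\times B(0,c),
\end{equation}
and the image of $I_n^j$ contains $[0,c]$.

Indeed, $\|u_n\|_{X(I_n^j)}\les1$. As $p>2$, \eqref{XS} gives $k$ with $2^{k\sigma}\|P_ku_n\|_{L^p(I_n^j;L^{q_1})}\gtrsim1$. Rescale so that $k=0$. By Bernstein's inequality, the rescaled interval has length $\gtrsim1$. For $\vartheta<1$ close to $1$, Lemma~\ref{Str} bounds $P_0u_n$ in $L^{\vartheta p}L^{\vartheta q_1}$. Hence $\|P_0u_n\|_{L^\infty_{t,x}}\gtrsim1$ on this interval by H\"older's inequality. Since $\nabla_{t,x}P_0u_n$ is bounded, a translation gives \eqref{box}.

\emph{Step 2.} We may assume that each sequence $h_n^i(h_n^j)^{-1}$ either converges, in which case we write $i\sim j$, or leaves every compact set. We claim that $\sim$ has finitely many classes.

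Let $f^j$ be the weak limit of $h_n^j\vec u_n(0)$, where $h_n^j$ acts through free waves. By \eqref{escape} and Bessel's inequality, $\sum\|f^j\|^2\le A_C^2$ when the sum runs over pairwise inequivalent indices. It suffices to show that $\|f^j\|\gtrsim1$ uniformly in $j$.

Fix $j$. Let $\tau_n\le0$ be the image of the time $0$, with $\tau_n\to\tau\in[-\infty,0]$. Then
\begin{equation}\label{duh}
S(-c)\vec u_n^j(c)=h_n^j\vec u_n(0)+\int_{\tau_n}^cS(-t)(0,F(u_n^j))\,dt,\qquad\|u_n^j\|_{S_p([\tau_n,c])}\le j+1 .
\end{equation}
By Lemma~\ref{weak}, $u_n^j$ converges weakly to a solution $U\in S_p((\tau,c])$. Pair \eqref{duh} with data whose Fourier transform lies in $C_c^\infty(\R^d\setminus\{0\})$. The integral becomes $\int_{\tau_n}^c\int F(u_n^j)\psi\,dx\,dt$, where $\psi$ is a free wave with data of the same kind. The inner integral converges for each $t$, and it is bounded on bounded time intervals.

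To control large $|t|$, take $q<2$ close to $2$. Put $\frac1{\tilde q}=\frac1q-\frac{p-1}{q_0}$ and $\delta=\frac dq-\frac d2$. Lemma~\ref{Str} gives $\|P_iu_n^j\|_{L^pL^{\tilde q}}\les_j2^{-i(\sigma+\delta)}$ on $[\tau_n,c]$. Since $0<\sigma+\delta<\mu$, Lemma~\ref{chain} shows that each $P_kF(u_n^j)$ is bounded in $L^1L^q$. As $\|\psi(t)\|_{L^{q'}}\to0$ when $t\to-\infty$, the tails of the time integral are uniformly small.

We may therefore pass to the limit in \eqref{duh}. Comparing with Duhamel's formula for $U$, we find that $S(-t)\vec U(t)\to f^j$ in $\HH$ as $t\downarrow\tau$. If $f^j$ is small, the small data theory gives $\|\vec U(c)\|\les\|f^j\|$. But $\|\vec U(c)\|\gtrsim1$ by \eqref{box}. The claim follows.

\emph{Step 3.} Some class is infinite. Fix $j_0$ in it and put $v_n=u_n^{j_0}$. Let $\tau_n^j$ be the image of $t_n^j$, with $\tau_n^j\to\tau^j\in[-\infty,\infty]$, and let $J=(\tau^0,\sup_j\tau^j)\supset(0,c)$. By Lemma~\ref{weak}, $v_n$ converges weakly to a solution $V$ on $J$.

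For $j\sim j_0$, \eqref{box} gives $\|V\|_{S_p((\tau^j,\tau^{j+1}))}\gtrsim1$. Thus $\|V\|_{S_p(J)}=\infty$, and so $\sup_J\|\vec V(t)\|\ge A_C$. Given $0<\eta\le\eta_0$, choose $t_1\in J$ with $\|\vec V(t_1)\|^2\ge A_C^2-\eta^2$. Then $\limsup_n\|\vec v_n(t_1)-\vec V(t_1)\|\le\eta$. By Lemma~\ref{weak}, $\limsup_n\|\vec v_n(t)-\vec V(t)\|\les\eta$ for every $t\in J$. Since $\eta$ is arbitrary, the convergence is strong.

We have $V\in S_p((\tau^0,c/2])$. If $\tau^0=-\infty$, Corollary~\ref{cont} bounds $v_n$ in $S_p((-\infty,c/2])$, contrary to the hypothesis on negative times. So $\tau^0$ is finite and $V$ extends past it. Corollary~\ref{cont} then gives $\vec v_n(\tau_n^0)\to\vec V(\tau^0)$. Since $\vec v_n(\tau_n^0)\in\GG_0\vec u_n(0)$, the lemma is proved.
\end{proof}

\begin{Proposition}\label{critical}
If $A_C<\infty$, there is a nonzero solution with the compactness property. Hence Theorem~\ref{rigid} implies Theorem~\ref{main}.
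\end{Proposition}

\begin{proof}
Take solutions on compact intervals, bounded in $\HH$ by $A_C+1/n$, whose $S_p$ norms tend to infinity. Translate time so that $t=0$ splits these norms equally. By Lemma~\ref{PS} we may assume that the data converge. Let $u$ be the maximal solution with the limiting data. By Corollary~\ref{cont}, its $S_p$ norm is infinite in both time directions and $\|\vec u(t)\|\le A_C$ for all $t$.

Lemma~\ref{PS} applies to $u(t_n+\cdot)$ for any times $t_n$. So every sequence $\vec u(t_n)$ has a subsequence that converges modulo $\GG_0$. Also $\inf_t\|\vec u(t)\|>0$ by the small data theory. Hence there are finitely many nonzero $f_i\in\HH$ such that, for each $t$, we have $\|g(t)\vec u(t)-f_i\|\le\|f_i\|/2$ for some $i$ and some $g(t)\in\GG_0$. No sequence $g(t_n)\vec u(t_n)$ tends weakly to $0$. If $g_n\vec u(t_n)$ converges, \eqref{escape} therefore shows that $g(t_n)g_n^{-1}$ stays in a compact set. Thus $\{g(t)\vec u(t)\}$ is precompact.
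\end{proof}

\subsection{The compactness property}
Let $u\ne0$ have the compactness property. Write $\vec u(t)=g_{\rho(t),x(t)}k(t)$, and let $K$ be the closure of $\{k(t)\}$. By the small data theory, $0\notin K$. By Corollary~\ref{cont} and \eqref{proper}, every maximal solution with data in $K$ stays in $\GG_0K$. It therefore has the compactness property as well.

Suppose that all solutions with data in $K$ exist on $[-T,T]$, which is true for small $T$. Their values form a compact subset of $\HH\setminus\{0\}$. So \eqref{proper} shows that
\begin{equation}\label{loc}
|t'-t|\le T\rho(t)\quad\Longrightarrow\quad t'\in(T_-,T_+),\quad\rho(t')\sim_T\rho(t),\quad|x(t')-x(t)|\les_T\rho(t).
\end{equation}
In particular, $\rho$ is bounded above and below on compact subintervals.

Let $e=\frac12|\nabla_{t,x}u|^2-\frac\iota{p+1}|u|^{p+1}$ be the energy density. Since $F(u)\in L^1_{\rm loc}L^2_{\rm loc}$, the local conservation laws of energy and momentum hold by mollification. In particular,
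\begin{equation}\label{flux}
\partial_te=\operatorname{div}(u_t\nabla u).
\end{equation}
When $\iota=1$ and $E=\int e\,dx$ vanishes, we have
\begin{equation}\label{zeroE}
\int\big(u_t^2-|\nabla u|^2+|u|^{p+1}\big)\,dx=\frac{p+3}2\|u_t\|_{L^2}^2+\frac{p-1}2\|\nabla u\|_{L^2}^2 .
\end{equation}

The following is \cite[Proposition~3.1]{DKM15}. We recall the argument, which rests on Levine's concavity method, because our range of $p$ is larger.

\begin{Lemma}\label{global}
A solution with the compactness property is global.
\end{Lemma}

\begin{proof}
Suppose $T_+<\infty$. Fix a small $T$ in \eqref{loc} and let $t_{n+1}=t_n+T\rho(t_n)$. Then $t_n\to T_+$ and $\sum\rho(t_n)<\infty$, so $x(t_n)$ converges to some $x_+$. Given $\varepsilon>0$, choose $R$ with $\|\chi_Rf\|\le\varepsilon$ on $K$. The small data theory and finite speed of propagation bound the $L^{d/a}$ norm of $u(t)$ on $\{|x-x(t_n)|>R\rho(t_n)+|t-t_n|\}$ by $C\varepsilon$. Hence $\vec u(t)$ is supported in $\{|x-x_+|\le T_+-t\}$.

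Let $y(t)=\|u(t)\|_{L^2}^2$. By the H\"older and Sobolev inequalities, $E$, $y$, and $y'$ all tend to $0$ as $t\to T_+$. So $E=0$, which is impossible if $\iota=-1$. If $\iota=1$, then $y''/2$ equals \eqref{zeroE}. Thus $y$ is strictly convex and positive, and $(y')^2\le\frac4{p+3}yy''$. It follows that $y^{-(p-1)/4}$ is concave. Such a function cannot tend to $+\infty$ at a finite time.
\end{proof}

\begin{Proposition}\label{sub}
If Theorem~\ref{rigid} is false, there is a nonzero global solution with the compactness property such that, for some $0<\beta<1$ and $C$,
\begin{equation}\label{standing}
\rho(t)\le1,\qquad|x(t)-x(t')|\le\beta|t-t'|+C\qquad(t,t'\in\R).
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1: the scale.} By Lemma~\ref{global}, \eqref{loc} holds for every $T$. Taking $t'=0$ gives $\rho(t)\le\max(|t|/T,C_T\rho(0))$. So $m_n=\sup_t(\rho(t)-|t|/n)$ is finite and positive. Choose $t_n$ with $\rho(t_n)-|t_n|/n\ge m_n/2$. Then $\rho(t)\le2\rho(t_n)+|t-t_n|/n$ for all $t$. In other words, the solution with data $k(t_n)$ has scale at most $2+|t|/n$ at time $t$. By Corollary~\ref{cont} and \eqref{proper}, a limit point of $k(t_n)$ generates a solution with scale at most $2$. After rescaling we may assume $\rho\le1$.

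\emph{Step 2: half-spaces.} For $f\in\HH$, $\omega\in S^{d-1}$, and $c\in\R$, let
\[
N(f,\omega,c)=\inf\{\|f'\|:\ f'=f\text{ on }\{x\cdot\omega>c\}\}.
\]
This function is $1$-Lipschitz in $f$. It is jointly continuous, because translations and rotations act continuously on $\HH$. It is nonincreasing in $c$, with limit $\|f\|$ as $c\to-\infty$ and limit $0$ as $c\to\infty$. Fix $0<\eta<\min_K\|f\|$ such that the small data theory applies to data of norm $2\eta$. By Dini's theorem, the set
\[
Z=\{(f,\omega,c)\in K\times S^{d-1}\times\R:N(f,\omega,c)=\eta\}
\]
is compact.

For every $f\in\HH$ we have $N(S(T)f,\omega,c+T)\to0$ as $T\to\infty$. Indeed, by density we may take $\hat f\in C_c^\infty(\R^d\setminus\R\omega)$. By nonstationary phase, $S(T)f$ and its derivatives are then $O((T+|x|)^{-n})$ for every $n$ on $\{x\cdot\omega>c+T-1\}$.

Let $(f,\omega,c)\in Z$, and let $U_f$ be the solution with data $f$. On $\{x\cdot\omega>c+t,\ t\ge0\}$ it agrees with a small solution, which scatters. Hence $N(\vec U_f(T),\omega,c+T)<\eta$ for some $T\ge1$. By continuity,
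\begin{equation}\label{gain}
N(\vec U_f(T),\omega,c+\beta T)<\eta
\end{equation}
for some $\beta<1$. This is an open condition on $(f,\omega,c)$. So there are $\beta\in(0,1)$ and $T_*$ such that every point of $Z$ satisfies \eqref{gain} for some $T\in[1,T_*]$.

\emph{Step 3: iteration.} Fix $\omega$ and $t_0$, and choose $c_0$ with $N(\vec u(t_0),\omega,c_0)=\eta$. Rescaling \eqref{gain} and using the intermediate value theorem, we find sequences with
\[
N(\vec u(t_n),\omega,c_n)=\eta,\qquad\rho(t_n)\le t_{n+1}-t_n\le T_*\rho(t_n),\qquad c_{n+1}\le c_n+\beta(t_{n+1}-t_n).
\]
Since $Z$ is compact, $|c_n-\omega\cdot x(t_n)|\les\rho(t_n)\le1$. By \eqref{loc}, $t_n\to\infty$, and $|x(t)-x(t_n)|\les1$ on $[t_n,t_{n+1}]$. Thus $\omega\cdot(x(t)-x(t_0))\le\beta(t-t_0)+C$ for $t\ge t_0$, with $C$ independent of $\omega$ and $t_0$.
\end{proof}

\section{Incoming and outgoing channels for the linear wave equation}\label{sec:channels}

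For $f=(f_0,f_1)$, $\lambda\in\R\setminus\{0\}$, and $\omega\in S^{d-1}$, put
\[
\tilde f(\lambda,\omega)=\hat f_1(\lambda\omega)-i\lambda\hat f_0(\lambda\omega).
\]
For $\xi=\lambda\omega$ with $\lambda>0$, the half sum of $\tilde f(\lambda,\omega)$ and $\tilde f(-\lambda,-\omega)$ is $\hat f_1(\xi)$, and their half difference is $-i|\xi|\hat f_0(\xi)$. Hence $f\mapsto\tilde f$ is an isomorphism of the complexification of $\HH$ onto $L^2(|\lambda|^{2m}d\lambda\,d\omega)$, where $m=\sigma+\frac{d-1}2$. It turns $S(t)$ into multiplication by $e^{-i\lambda t}$.

Let $N_0=\mu+d$, fix an integer $M_0\ge m+N_0$, and define the distribution
\[
\RR f(s,\omega)=\frac1{2\pi}\int e^{i\lambda s}\lambda^{M_0}\tilde f(\lambda,\omega)\,d\lambda .
\]
This is a derivative of the translation representation of \cite{LP}; it is built from $s$-derivatives of the Radon transforms of $f_0$ and $f_1$. In particular,
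\begin{equation}\label{supp}
\operatorname{supp}f\subset\{|x|\le r\}\quad\Longrightarrow\quad\operatorname{supp}\RR S(-t)f\subset\{|s+t|\le r\}.
\end{equation}
Choose smooth functions $\zeta_\pm(s)$ with $\zeta_++\zeta_-=1$ and $\zeta_\pm=0$ for $\pm s\le-1/2$. Define operators $\Pi_\pm$ by
\[
\RR\Pi_\pm f=P_{>0}(\zeta_\pm\RR f).
\]
Here the Littlewood--Paley operators act in $s$ with the same radial symbols as before, so that $\RR P_k=P_k\RR$.

\begin{Lemma}\label{Pi}
Let $w\in\WW$. The constants below do not depend on $w$.

\textup{(a)} If $f,A_\pm\in\HH$ and $\RR(f-A_\pm)$ is supported in $\{\pm s\le-1\}$, then $P_{>0}f=\Pi_+A_++\Pi_-A_-$.

\textup{(b)} We have $\|P_k\Pi_\pm f\|\les\sum_j2^{-N_0|j-k|}\|P_jf\|$. In particular, $\|\Pi_\pm f\|_w\les\|f\|_w$.

\textup{(c)} Let $h\in L^1(\R^{1+d})$ be supported in $\{|t|\le L,\ |y|\le L+1\}$, and suppose that $f=\int S(-t)(0,h(t))\,dt$ lies in $\HH$. If $\Lambda\ge8(L+1)$, then
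\[
\|P_2\Pi_\pm f\|+\|\chi_\Lambda\Pi_\pm f\|_w\les_{L,\Lambda}\|h\|_{L^1}.
\]
\end{Lemma}

\begin{proof}
(a) The hypothesis gives $\zeta_\pm\RR f=\zeta_\pm\RR A_\pm$. Add these two identities.

(b) The left side vanishes for $k<0$, so let $k\ge0$. We have $\|\RR P_jf\|_{L^2}\sim2^{j(M_0-m)}\|P_jf\|$. The operator $P_k\zeta_\pm$ is bounded on $L^2$. So a term with $j\le k+3$ contributes $O(2^{(j-k)(M_0-m)}\|P_jf\|)$. For $j\ge k+4$ we may replace $\zeta_\pm$ by $P_{>j-4}\zeta_\pm$, which is $O(2^{-nj})$ in $L^\infty$ for every $n$. This proves (b).

(c) Bernstein's inequality gives $\|P_jf\|\les2^{j(\sigma+d/2)}\|h\|_{L^1}$, so the first bound follows from (b). Next, $\tilde f=\iint e^{-i\lambda(y\cdot\omega-t)}h(t,y)\,dy\,dt$. By the Leibniz rule,
\[
\widetilde{\Pi_\pm f}(\lambda,\omega)=(1-\varphi(\lambda))\iint e^{-i\lambda(y\cdot\omega-t)}\big[(1+i\lambda^{-1}\partial_s)^{M_0}\zeta_\pm\big](y\cdot\omega-t)\,h(t,y)\,dy\,dt .
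\]
Each component of $\Pi_\pm f$ is therefore obtained by integrating $h$ against a sum of two kernels
\[
\int e^{i(x-y)\cdot\xi\pm it|\xi|}b(t,y,\xi)\,d\xi .
\]
Here $b$ is a symbol of order at most $0$ in $\xi$ that vanishes for $|\xi|\le1$, with bounds uniform on the support of $h$. On the support of $\chi_\Lambda$ we have $|x|\ge4(L+1)$, so the gradient of the phase has length at least $|x|/2$. Integration by parts shows that every Schwartz seminorm of $\chi_\Lambda\Pi_\pm f$ is $O(\|h\|_{L^1})$.
\end{proof}

\section{Decay results for solutions with the compactness property}\label{sec:decay}

In this section, $u$ is a global solution with the compactness property that satisfies \eqref{standing}. Let $\vec U(t)=\vec u(t,x(t)+\cdot)$, and let $U(t)$ be its first component. For dyadic $R\ge1$ and $\vartheta\in\{0,\nu\}$, define
\[
\varepsilon(R)=\sup_t\|\chi_R\vec U(t)\|,\qquad b_\vartheta(R)=\sup_t\sup_k\max(1,2^kR)^\vartheta\|P_k(\chi_R\vec U(t))\|.
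\]
Since $\rho\le1$, compactness gives $b_0(R)\les\varepsilon(R)\to0$ as $R\to\infty$. Put $\kappa_0=d-2-a=d-pa>0$. The embedding $\dot B^{s_p}_{2,\infty}\subset L^{d/a,\infty}$ yields
\begin{equation}\label{ann}
\int_{|x|\le CR}|\chi_RU(t)|^n\,dx\les_CR^{d-na}b_0(R)^n,\qquad n\in\{p,p+1\}.
\end{equation}

Fix $L$ with $(1-\beta)L\ge3$, and fix a dyadic $\Lambda\ge8(L+1)$. Given $t_0\in\R$ and a dyadic $R\ge R_0$, with $R_0$ large, set
\begin{equation}\label{v}
v(t,x)=R^au(t_0+Rt,x(t_0)+Rx),\qquad y(t)=\frac{x(t_0+Rt)-x(t_0)}R .
\end{equation}
By \eqref{standing}, $|y(\pm L)|\le\beta L+1\le L-2$. Let $v^0$, $v^+$, $v^-$ be the solutions with data $\chi_1(\cdot-y(t))\vec v(t)$ at the times $t=0$, $L$, $-L$, respectively. They are global, with $S_p(\R)$ norm $O(\varepsilon(R))$.

\begin{Lemma}\label{identity}
We have $P_{>0}\vec v(0)=\Pi_+A_++\Pi_-A_-$, where
\begin{equation}\label{A}
A_\pm=-\int_0^{\pm L}S(-t)(0,F(v))\,dt-\int_{\pm L}^{\pm\infty}S(-t)(0,F(v^\pm))\,dt .
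\end{equation}
\end{Lemma}

\begin{proof}
By compactness and \eqref{escape}, $S(-t)\vec v(t)\rightharpoonup0$ as $t\to\pm\infty$. Let $z(t)=S(-t)(\vec v(t)-\vec v^{\,+}(t))$. Duhamel's formula shows that $\vec v(0)-A_+$ is the weak limit of $z(L)-z(t)$ as $t\to\infty$. For $t\ge L$, finite speed of propagation shows that $\vec v(t)-\vec v^{\,+}(t)$ is supported where
\[
|x|\le|y(L)|+1+(t-L)\le t-1 .
\]
By \eqref{supp}, $\RR z(t)$ is supported in $\{s\le-1\}$. Hence so is $\RR(\vec v(0)-A_+)$. In the same way, $\RR(\vec v(0)-A_-)$ is supported in $\{s\ge1\}$. Now apply Lemma~\ref{Pi}(a).
\end{proof}

\begin{Proposition}\label{decay}
Let $0<\kappa<\kappa_0$. Then $b_0(R)\les R^{-\kappa}$, and $\sup_t\|P_k\vec u(t)\|\les2^{\kappa k}$ for $k\le0$. If $b_\nu(R)$ is finite for every $R$, then also $b_\nu(R)\les R^{-\kappa}$.
\end{Proposition}

\begin{proof}
Let $w_k=\max(1,2^k)^\vartheta$. Split $A_\pm=A_\pm^{\rm in}+A_\pm^{\rm out}$, where
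\[
A_\pm^{\rm in}=-\int_0^{\pm L}S(-t)(0,h)\,dt,\qquad h=F(v)-F(v^0).
\]
The term $A_\pm^{\rm out}$ involves only the small solutions $v^0$ and $v^\pm$. Theorem~\ref{LWP}(c) gives
\[
\|A_\pm^{\rm out}\|_w\les\varepsilon(R)^{p-1}b_\vartheta(R).
\]
For $|t|\le L$, the function $h(t)$ is supported in $\{|x|\le L+1\}$. On this ball, the integral of $|v^0|^p$ is $O(b_0(R)^p)$, by Theorem~\ref{LWP}(c) and the embedding used for \eqref{ann}. To integrate $|v|^p$, we return to the original variables and apply \eqref{ann} on dyadic annuli around the center. Altogether,
\[
\sup_{|t|\le L}\|h(t)\|_{L^1}\les\Phi(R):=R^{-\kappa_0}+\sum_{\substack{1\le r\le R\\ r\text{ dyadic}}}\Big(\frac rR\Big)^{\kappa_0}\varepsilon(r)^{p-1}b_0(r).
\]

Lemmas~\ref{Pi} and~\ref{identity} with $\vartheta=0$ now give $\|P_2\vec v(0)\|\les\Phi(R)$. Since $t_0$ is arbitrary,
\begin{equation}\label{low}
\sup_t\|P_k\vec u(t)\|\les\Phi(2^{2-k})\qquad\text{if }2^{2-k}\ge R_0 .
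\end{equation}
Hence $\|P_{\le0}\vec v(0)\|_w\les\sup_{R'\ge R}\Phi(R')$. Multiply the identity $\vec v(0)=P_{\le0}\vec v(0)+\Pi_+A_++\Pi_-A_-$ by $\chi_\Lambda$. Lemmas~\ref{cut} and~\ref{Pi} give
\begin{equation}\label{rec}
b_\vartheta(\Lambda R)\les\varepsilon(R)^{p-1}b_\vartheta(R)+\sup_{R'\ge R}\Phi(R'),\qquad R\ge R_0 .
\end{equation}

For $R_*\ge1$, let $B=\sup_R\min(R,R_*)^\kappa b_0(R)$, which is finite. For any $R_1$, we split the sum defining $\Phi$ at $r=R_1$ and use $\kappa<\kappa_0$ to get
\[
\min(R,R_*)^\kappa\Phi(R)\le C(R_1)+CB\sup_{r\ge R_1}\varepsilon(r)^{p-1}.
\]
When $\vartheta=0$, the first term on the right of \eqref{rec} is at most $\Phi(R)$. Taking $R_1$ large, we deduce $B\le C'(R_1)+B/2$, with constants independent of $R_*$. Letting $R_*\to\infty$ gives $b_0(R)+\Phi(R)\les R^{-\kappa}$. With \eqref{low}, this proves the first two assertions.

Finally, \eqref{rec} now gives $b_\nu(\Lambda R)\le\frac12\Lambda^{-\kappa}b_\nu(R)+CR^{-\kappa}$ for large $R$. The last assertion follows by iteration.
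\end{proof}

Note that $s_p-\kappa_0=2-d/2$ and $p(a+\kappa_0)=p(d-2)>d+2$. Proposition~\ref{decay} and \eqref{ann} therefore give
\begin{gather}
\sup_t\|\vec u(t)\|_{\HH^\gamma}<\infty\qquad\text{for }2-\tfrac d2<\gamma\le s_p,\label{neg}\\
\sup_t\int_{|x|\ge r}\big(|U(t)|^p+|U(t)|^{p+1}\big)\,dx\les(1+r)^{-2}\qquad\text{for }r\ge0.\label{tail}
\end{gather}
In particular, $u$ has finite energy. In dimension three, a tail of size $1/|x|$ would prevent \eqref{neg} from reaching $\gamma=1/2$. The next lemma shows that such a tail does not change with time.

\begin{Lemma}\label{quarter}
We have $\sup_{t,t'}\|\vec U(t)-\vec U(t')\|_{\HH^{1/4}}<\infty$.
\end{Lemma}

\begin{proof}
For $d\ge4$ this follows from \eqref{neg}. Let $d=3$, and take $(t_0,x(t_0))$ as the origin. For each $\omega$, let $H_\pm$ be the image of the measure $1_{\pm t>0}F(u)\,dt\,dy$ under the map $(t,y)\mapsto s=y\cdot\omega-t$.

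By \eqref{standing}, for $r\ge1$ the set of times with $|\omega\cdot x(t)-t-s|\le r$ has diameter $O(r)$. At all other times, the slab $\{|y\cdot\omega-t-s|\le1\}$ lies at distance at least $r-1$ from $x(t)$. Summing \eqref{tail} over dyadic $r$, we see that $H_\pm$ has variation $O(1)$ on every unit interval. Similarly, $t>0$ and $y\cdot\omega\ge t$ imply $|y-x(t)|\ge(1-\beta)t-C$. So $1_{s>0}H_+$ has total variation $O(1)$, and so does $1_{s\le0}H_-$.

Since $S(-t)\vec u(t)\rightharpoonup0$ as $t\to\pm\infty$, Duhamel's formula gives
\[
\widetilde{\vec U(t_0)}=-\widehat{H_+}=\widehat{H_-}\qquad\text{as distributions on }\{\lambda\ne0\}\times S^2 .
\]
Thus $H_++H_-$, tested against any smooth function of $\omega$, is a polynomial in $s$. By the bound on unit intervals, it is a constant. Hence $H_++H_-=q(\omega)\,ds$ with $q$ bounded. A change of origin only shifts $s$, so $q$ does not depend on $t_0$. From
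\[
H_-=q\,1_{s>0}\,ds+1_{s\le0}H_--1_{s>0}H_+
\]
we get $\widetilde{\vec U(t_0)}=q(\omega)/(i\lambda)+O(1)$, uniformly in $t_0$. The transform of $\vec U(t)-\vec U(t')$ is therefore bounded. This controls the low frequencies in $\HH^{1/4}$, and the norm of $\HH$ controls the high ones.
\end{proof}

\section{A weighted estimate for the Helmholtz equation}\label{sec:helm}

The next lemma is a Carleman estimate with power weights, of the kind used in unique continuation and in the study of embedded eigenvalues (compare \cite{Kato,JK,KT}). We need a version whose constant does not depend on the frequency and which does not assume that the left side is finite. We therefore give the proof.

\begin{Lemma}\label{Carl}
Let $\lambda\in\R\setminus\{0\}$, and let $\tau\in\mathbb Z+\frac12$ with $\tau\ge d/2$. Suppose that $w\in H^1_{\rm loc}(\R^d)$, $\nabla w\in L^2$, and $f=(\Delta+\lambda^2)w\in L^2_{\rm loc}$. Then
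\[
\tau\big\||x|^{\tau-d/2}w\big\|_{L^2}\le C(d)\big\||x|^{\tau+2-d/2}f\big\|_{L^2}.
\]
\end{Lemma}

\begin{proof}
Assume that the right side is finite. By orthogonality, it suffices to treat the coefficients $w(r)$, $f(r)$ of a single spherical harmonic of degree $l$. Put $n=l+\frac{d-2}2$, $\tau_0=\tau-\frac{d-2}2\ge1$, and $r=e^s$. The functions $z=r^\tau w$ and $G=r^{\tau+2}f$ of $s$ satisfy
\begin{equation}\label{ode}
z''-2\tau_0z'+(\tau_0^2-n^2+\lambda^2e^{2s})z=G .
\end{equation}
We shall prove $\tau_0\|z\|_2\le3\|G\|_2$, with norms taken in $L^2(ds)$.

\emph{Step 1: $z$, $z'$, and $e^sz$ lie in $L^2(ds)$.} Near $s=-\infty$, this follows from $w\in H^1_{\rm loc}$ and $\tau\ge d/2$. For $r\ge1$, the function $y=r^{(d-1)/2}w$ solves
\[
y_{rr}+\big(\lambda^2-(n^2-\tfrac14)r^{-2}\big)y=g:=r^{(d-1)/2}f .
\]
Here $r^{j+1}g\in L^2(dr)$, where $j=\tau+1-d/2\ge1$. The homogeneous equation has a basis of solutions that are asymptotic in $C^1$ to $e^{\pm i\lambda r}$. Variation of constants from infinity gives a solution $y_*$ with $|y_*|+|\partial_ry_*|\les_{\lambda,n}\int_r^\infty|g|$. By Hardy's inequality, $r^j(|y_*|+|\partial_ry_*|)\in L^2(1,\infty)$.

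The difference $y-y_*$ solves the homogeneous equation. Since $\nabla w\in L^2$, we have $(\partial_r-\frac{d-1}{2r})(y-y_*)\in L^2(1,\infty)$. As $\lambda\ne0$, this forces $y=y_*$, and Step 1 follows.

\emph{Step 2.} Multiply \eqref{ode} by $\bar z'$ and by $\bar z$, take real parts, and integrate. By Step 1 the boundary terms are integrable functions of $s$, so they vanish along suitable sequences. We obtain
\begin{align*}
2\tau_0\|z'\|_2^2+\lambda^2\|e^sz\|_2^2&=-\operatorname{Re}\langle G,z'\rangle,\\
(\tau_0^2-n^2)\|z\|_2^2&=\operatorname{Re}\langle G,z\rangle+\|z'\|_2^2-\lambda^2\|e^sz\|_2^2 .
\end{align*}
The first identity gives $\|z'\|_2\le\|G\|_2/(2\tau_0)$ and $\lambda^2\|e^sz\|_2^2\le\|G\|_2^2/(2\tau_0)$. Since $\tau_0-n\in\mathbb Z+\frac12$, we have $|\tau_0^2-n^2|\ge\tau_0/2$. The second identity then gives $\frac{\tau_0}2\|z\|_2^2\le\|G\|_2\|z\|_2+\|G\|_2^2/\tau_0$. Hence $\tau_0\|z\|_2\le3\|G\|_2$.
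\end{proof}

\section{Rigidity argument}

We now prove Theorem~\ref{rigid}. Suppose that it is false, and let $u$ be the solution given by Proposition~\ref{sub}. By \eqref{neg}, the energy $E=\int e\,dx$ and the momentum $P=-\int u_t\nabla u\,dx$ are finite and conserved.

\subsection{Step 1}
We first show that the solution travels along a straight line at a fixed scale.

\begin{Lemma}\label{line}
We have $E\ne0$, $\inf_t\rho(t)>0$, and $x(t)=\ell t+O(1)$, where $\ell=P/E$ satisfies $|\ell|<1$.
\end{Lemma}

\begin{proof}
Suppose $E=0$. Then $\iota=1$. Let $z_k(t)=\int(P_{>k}u)\,u_t\,dx$. This expression is translation invariant, so it can be computed from $\vec U(t)$. By duality,
\[
|z_k(t)-z_k(t')|\les\|\vec U(t)-\vec U(t')\|_{\HH^{1/4}}\big(\|\vec u(t)\|_{\HH^{3/4}}+\|\vec u(t')\|_{\HH^{3/4}}\big).
\]
As $k\to-\infty$, the derivative $z_k'$ converges boundedly to \eqref{zeroE}. Lemma~\ref{quarter} therefore gives
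\[
\int_{t'}^t\|\vec u(\tau)\|_{\HH^1}^2\,d\tau\les\|\vec u(t)\|_{\HH^{3/4}}+\|\vec u(t')\|_{\HH^{3/4}} .
\]
The right side is bounded by \eqref{neg}. So $\|\vec u\|_{\HH^1}\to0$ along some sequences $t\to\infty$ and $t'\to-\infty$. By interpolation with the bound in $\HH^{2/3}$, the right side tends to $0$ along them. Thus $u=0$, a contradiction. Hence $E\ne0$.

Suppose $\rho(t_n)\to0$. By compactness, $\|P_k\vec u(t_n)\|\to0$ for each $k$. With \eqref{neg}, this gives $\|\vec u(t_n)\|_{\HH^1}\to0$. Since $\int|u|^{p+1}\les\|u\|_{L^{d/a}}^{p-1}\|\nabla u\|_{L^2}^2$, we get $E=0$. So $\inf\rho>0$.

Let $1/4\le\gamma<1$. If $\|f\|_{\HH^\gamma}\les1$ and $\sup_k\|P_k(\chi_Rf)\|\les R^{-\kappa}$, then
\[
\|\chi_Rf\|_{\HH^1}\les\sum_k\min\big(2^{k(1-\gamma)},2^{-k\sigma}R^{-\kappa}\big)\les R^{-\kappa(1-\gamma)/(s_p-\gamma)} .
\]
We take $\kappa$ slightly below $s_p-\frac12$, which is allowed because $s_p-\frac12\le\kappa_0$. For $f=\vec U(t)-\vec U(0)$ we use $\gamma=1/4$; the rate of decay then exceeds $1/2$, because $s_p>1$. For $f=\vec U(t)$ we use $\gamma$ close to $1/2$; the rate is then as close to $1/2$ as we wish. Let $e_U(t,y)=e(t,x(t)+y)$. By the Cauchy--Schwarz inequality and \eqref{tail}, there is $\delta>0$ with $\int_{|y|\ge R}|e_U(t)-e_U(0)|\,dy\les R^{-1-\delta}$. Hence
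\begin{equation}\label{moment}
\sup_t\int|y|\,|e_U(t,y)-e_U(0,y)|\,dy<\infty .
\end{equation}

Let $\phi_R(x)=x\varphi(x/R)$. By \eqref{flux}, $\int\phi_R(e(t)-e(0))\,dx\to tP$ as $R\to\infty$. For fixed $t$, we also have $\phi_R(x(t)+y)-\phi_R(y)\to x(t)$ pointwise and boundedly. Therefore
\[
tP=E\,(x(t)-x(0))+\int y\,\big(e_U(t,y)-e_U(0,y)\big)\,dy .
\]
By \eqref{moment}, $x(t)=\ell t+O(1)$. By \eqref{standing}, $|\ell|\le\beta<1$.
\end{proof}

From now on we take $\rho\equiv1$ and $x(t)=\ell t$. Section~\ref{sec:decay} still applies, and $\{\vec U(t)\}$ now has compact closure in $\HH\setminus\{0\}$.

\subsection{Step 2}
Next we obtain pointwise bounds.

\begin{Lemma}\label{point}
The function $u$ is uniformly continuous on $\R^{1+d}$. For every $\delta>0$,
\[
|u(t,x)|\les_\delta\langle x-\ell t\rangle^{-(d-2)+\delta}.
\]
\end{Lemma}

\begin{proof}
Let $v$ be as in \eqref{v}, and let $w\in\WW$ be bounded. Then $W=\sup_t\|\vec v(t)\|_w$ is finite and does not depend on $t_0$. All constants below are independent of $w$ and $t_0$. By Lemmas~\ref{identity} and~\ref{Pi}(b),
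\begin{equation}\label{W}
\|\vec v(0)\|_w\le C\big(1+\|A_+\|_w+\|A_-\|_w\big).
\end{equation}
By Theorem~\ref{LWP}(c) and Lemma~\ref{cut}, the second integral in \eqref{A} has norm at most $C\varepsilon(R)^{p-1}W$. Fix $R$ so large that these integrals contribute at most $W/4$ to the right side of \eqref{W}.

By Corollary~\ref{cont}, as $t_0$ varies the solutions $v$ form a precompact subset of $S_p([-L,L])$. So for each $\eta>0$ we have $|v|\le C_\eta+v'$, where $\|v'\|_{S_p([-L,L])}\le\eta$. On $[-L,L]$, Theorem~\ref{LWP}(c) gives
\begin{align*}
w_j2^{j\sigma}\|(\MM v)^{p-1}\MM P_jv\|_{L^1L^2}&\les\eta^{p-1}w_jX_j(v)+C_\eta^{p-1}w_j2^{j\sigma}\|P_jv\|_{L^\infty L^2}\\
&\les(\eta^{p-1}+C_\eta^{p-1}2^{-j})W .
\end{align*}
We use this for $j>j_0$. For $j\le j_0$ the left side is $O(2^{\nu j_0})$. Choose $\eta$ small and then $j_0$ large. By Lemma~\ref{chain} and \eqref{B}, the first integrals in \eqref{A} then contribute at most $W/4+C$ to \eqref{W}.

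Taking the supremum over $t_0$, we get $W\le W/2+C$. Now let $w_k$ increase to $\max(1,2^k)^\nu$. This gives $\sup_t\|P_k\vec u(t)\|\les\min(1,2^{-\nu k})$. By Bernstein's inequality,
\[
\|P_ku\|_{L^\infty}+2^{-k}\|\nabla_{t,x}P_ku\|_{L^\infty}\les2^{ak}\min(1,2^{-\nu k}).
\]
Since $\nu>a$, the function $u$ is bounded and uniformly continuous. Moreover, $b_\nu(R)$ is finite for every $R$, by Lemma~\ref{cut}. Proposition~\ref{decay} then gives
\[
\|\chi_RU(t)\|_{L^\infty}\les\sum_k2^{ak}\max(1,2^kR)^{-\nu}b_\nu(R)\les R^{-a-\kappa}
\]
for every $\kappa<\kappa_0=d-2-a$.
\end{proof}

\subsection{Step 3}
Let $\mathcal L$ be a Lorentz transformation that maps the time axis to the line $x=\ell t$, and put $u_*=u\circ\mathcal L$. Then $u_*$ is uniformly continuous and $\Box u_*=F(u_*)$. Since $(d-2)(p-1)>4$ and $(d-2)p>d+2$, Lemma~\ref{point} and \eqref{neg} give
\begin{equation}\label{rest}
|u_*|^{p-1}\les\langle x\rangle^{-4},\qquad|u_*|^p\les\langle x\rangle^{-d-2},\qquad\int_{-T}^T\int_{|x|<R}|\nabla u_*|^2\,dx\,dt\les T+R .
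\end{equation}
Let $\Omega$ be the closure of the set of time translates of $u_*$ under locally uniform convergence. It is a compact metrizable space on which time translations act continuously. Its elements solve the equation and obey the two pointwise bounds in \eqref{rest}.

\begin{Lemma}\label{stat}
The set $\Omega$ contains a time-independent function $Q$ with $\nabla Q\in L^2$.
\end{Lemma}

\begin{proof}
Following Krylov and Bogolyubov, let $\mathbb P$ be a weak limit point, as $T\to\infty$, of the measures $\frac1{2T}\int_{-T}^T\delta_{u_*(t+\cdot,\cdot)}\,dt$. It is a translation invariant probability measure on $\Omega$. The functional $\psi\mapsto\int_{|x|<R}|\nabla\psi(0,x)|^2dx$ is lower semicontinuous on $\Omega$. So \eqref{rest} gives, after letting $R\to\infty$,
\begin{equation}\label{mean}
\int_\Omega\int_{\R^d}|\nabla\psi(0,x)|^2\,dx\,d\mathbb P(\psi)<\infty .
\end{equation}

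Fix $h\in\R$, and define continuous functions $\mathbf w,\mathbf f:\R^d\to L^2(\Omega)$ by
\[
\mathbf w(x)(\psi)=\psi(h,x)-\psi(0,x),\qquad\mathbf f(x)(\psi)=F(\psi(h,x))-F(\psi(0,x)).
\]
By \eqref{rest},
\begin{equation}\label{pot}
\|\mathbf f(x)\|_{L^2(\Omega)}\les\langle x\rangle^{-4}\|\mathbf w(x)\|_{L^2(\Omega)},\qquad\|\mathbf f(x)\|_{L^2(\Omega)}\les\langle x\rangle^{-d-2}.
\end{equation}

Time translations form a strongly continuous unitary group on the separable space $L^2(\Omega)$. By the spectral theorem, we can identify $L^2(\Omega)$ with $L^2(\Sigma)$ for a finite measure space $\Sigma$, in such a way that this group is multiplication by $e^{it\lambda(\alpha)}$, $\alpha\in\Sigma$. Write $w_\alpha(x)$ and $f_\alpha(x)$ for the functions corresponding to $\mathbf w$ and $\mathbf f$. Test the equations for $\psi(h+\cdot,\cdot)$ and $\psi$ against a countable dense family of products $\phi_1(t)\phi_2(x)$, and subtract. For almost every $\alpha$, we find that
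\[
(\Delta+\lambda(\alpha)^2)w_\alpha=-f_\alpha .
\]
By \eqref{mean}, $w_\alpha\in H^1_{\rm loc}$ and $\nabla w_\alpha\in L^2$ for almost every $\alpha$. By its definition, $w_\alpha$ contains the factor $e^{ih\lambda(\alpha)}-1$, so it vanishes when $\lambda(\alpha)=0$.

Thus the conclusion of Lemma~\ref{Carl} holds for almost every $w_\alpha$. We square it and integrate in $\alpha$. Let $J(\tau)=\||x|^{\tau-d/2}\mathbf w\|_{L^2(\R^d\times\Omega)}$. For $\tau\in\mathbb Z+\frac12$ with $\tau\ge d/2$, we obtain from \eqref{pot} that
\[
\tau J(\tau)\le C\big\||x|^{\tau+2-d/2}\mathbf f\big\|_{L^2(\R^d\times\Omega)}\le C'\min\big(J(\tau-1),J(\tau)\big),
\]
with constants independent of $\tau$. For $\tau=d-\frac12$ the middle term is finite, by the second bound in \eqref{pot}. By induction, $J(\tau)$ is finite for all such $\tau\ge d-\frac12$. Taking $\tau>C'$ gives $J(\tau)=0$, so $\mathbf w=0$.

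This holds for every rational $h$. By continuity, $\mathbb P$-almost every $\psi$ is independent of time. By \eqref{mean}, almost every $\psi$ also has its gradient in $L^2(\R^d)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{rigid} and~\ref{main}]
The function $Q$ of Lemma~\ref{stat} solves $-\Delta Q=F(Q)$ and lies in $\dot H^1\cap L^{p+1}\cap L^\infty$. Multiplication by $Q$, and Pohozaev's identity, give
\[
\int|\nabla Q|^2=\iota\int|Q|^{p+1},\qquad\frac{d-2}2\int|\nabla Q|^2=\frac{\iota d}{p+1}\int|Q|^{p+1}.
\]
Since $p\ne\frac{d+2}{d-2}$, we have $Q=0$. Thus $0\in\Omega$, and there are times $t_n$ such that $u(t_n+\cdot,\ell t_n+\cdot)\to0$ locally uniformly.

On the other hand, a subsequence of $\vec U(t_n)$ converges in $\HH$ to some $f\ne0$. By Corollary~\ref{cont}, the solution with data $f$ is the limit of these translates, so it vanishes. This contradiction proves Theorem~\ref{rigid}. Theorem~\ref{main} follows by Proposition~\ref{critical}.
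\end{proof}

\section{Appendix: Two results from harmonic analysis}

\begin{proof}[Proof of Lemma~\ref{chain}]
By scaling we may take $k=0$. Let $v=P_{\le0}u$. Since
\[
|F(u)-F(v)|\les(\MM u)^{p-1}\sum_{j>0}|P_ju|
\]
and $|P_0h|\les\MM h$, the term $P_0(F(u)-F(v))$ obeys the required bound. By translation, it remains to prove that
\[
|P_0F(v)(0)|\les A^{p-1}B,\qquad A=\MM u(0),\qquad B=\sum_{j\le0}2^{\mu j}\MM P_ju(0).
\]
We may assume $0<A,B<\infty$. Put $h=\min(1,(B/A)^{1/\mu})$ and $m_j=\min(A,\MM P_ju(0))$. The kernels of the Littlewood--Paley operators are Schwartz functions. Hence, for $j\le0$ and integers $n\ge0$,
\[
|v(y)|\les A\langle y\rangle^{d+1},\qquad|\nabla^nP_ju(y)|\les_n2^{nj}m_j\langle y\rangle^{d+1}.
\]
We have $\sum_{j\le0}2^{\mu j}m_j\les\min(A,B)=Ah^\mu$. Splitting the sum at $2^j=h$, we also get $\sum_{j\le0}2^{nj}m_j\les Ah^n$ for $0<n<\mu$.

It follows that, for $r\ge1$, the function $V=A^{-1}v(\cdot/h)$ has $C^\mu$ norm $O(r^{d+1})$ on $B(0,hr)$. Now $\mu>1$, and the $C^\mu$ norm of $F$ on $[-T,T]$ grows polynomially in $T$. So $F(V)$ has $C^\mu$ norm $O(r^C)$ on the same ball. By the homogeneity of $F$, the function $F(v)$ differs from its Taylor polynomial of degree $[\mu]$ at $0$ by $O(A^ph^\mu\langle y\rangle^{C'})$. The kernel of $P_0$ annihilates polynomials. Hence $|P_0F(v)(0)|\les A^ph^\mu\le A^{p-1}B$.
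\end{proof}

\begin{proof}[Proof of Lemma~\ref{cut}]
It suffices to estimate $\phi f$, where $\phi=1-\chi_R\in C_c^\infty$. Since $s_p<d/2$, Bernstein's inequality bounds $P_{\le0}f$ and each of its derivatives in $L^\infty$ by $C\|f\|_w$. So $\|\phi P_{\le0}f\|_w\les\|f\|_w$. For $j>0$ and each component $f_i$, the rapid decay of $\hat\phi$ gives
\[
\|P_k(\phi P_jf_i)\|_{L^2}\les_n2^{-n|j-\max(k,0)|}\|P_jf_i\|_{L^2}
\]
for every $n$. We sum over $j$, using $\sigma>0$ when $k<0$, and using $w_k\le2^{\nu|j-k|}w_j$ when $k\ge0$.
\end{proof}

\end{document}
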